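# Entire free boundary graphs in dimension eight

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a classical solution of the one-phase Bernoulli problem in $\mathbb R^8$ whose free boundary is the graph of a non-affine analytic function on $\mathbb R^7$. This answers a question of De Silva, and is the free boundary analogue of the Bombieri–De Giorgi–Giusti graph. For every smooth combustion nonlinearity $f$ with $f'(0)>0$, we also construct a monotone solution of $\Delta u=f(u)$ in $\mathbb R^8$, with limits $0$ and $+\infty$, that is not one-dimensional. By known rigidity theorems, the dimension is optimal in both results.

## 1. Introduction

The one-phase Bernoulli problem is
$$u\ge0,\qquad \Delta u=0\ \text{ in }\{u>0\},\qquad |\nabla u|=1\ \text{ on }\partial\{u>0\}.\tag{1.1}$$
It is the Euler–Lagrange equation of the Alt–Caffarelli energy $\int|\nabla u|^2+\mathbf 1_{\{u>0\}}$ [AC]. De Silva [D1] asked whether (1.1) has an entire solution whose free boundary is a non-planar graph, and predicted that one exists in dimension eight.

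### Previous results

De Silva [D1] developed the local theory and gave a construction conditional on a pair of global barriers. De Silva and Jerison found a singular minimizing cone in $\mathbb R^7$ [DJ1]. They also proved a gradient bound for free boundary graphs, with this problem as the intended application [DJ2].

Minimizing cones are flat in dimensions at most four [CJK, JS] and, by the recent preprint [O], in dimensions five and six. Engelstein, Fernández-Real and Yu [EFY, Theorem 1.1] proved that if minimizing cones in $\mathbb R^{n-1}$ are flat, then every viscosity solution in $\mathbb R^n$ whose zero set is the subgraph of a continuous function is a half-space solution. So there is no example for $n\le7$.

Under the same assumption on cones, [EFY] proves a theorem of De Giorgi type for the combustion equation $\Delta u=f(u)$ studied in [FR, AS]: monotone solutions with limits $0$ and $+\infty$ are one-dimensional.

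On the existence side, [EFY] records that no analogue of the construction in [BDG] had been found, and to our knowledge none has been found since, in any dimension. The smooth non-flat minimizers in $\mathbb R^7$ from [DJS, ESV] are not graphs. The examples in dimension nine from [DKW, K] concern the Allen–Cahn equation and its free boundary version, and are modeled on minimal graphs.

### New results

Write $X=(x,y)\in\mathbb R^7\times\mathbb R$ and $x=(x',x'')\in\mathbb R^5\times\mathbb R^2$. Put $p=|x'|$, $q=|x''|$, $r=|x|$. "Invariant" means invariant under $O(5)\times O(2)$. Let
$$U(x)=c_*\,\frac{8p^4-8p^2q^2-q^4}{p^3},$$
with $c_*>0$ as in Section 2. We set $U=-\infty$ where $p=0$, and $U_+=\max(U,0)$.

**Theorem A.** *There are a classical solution $u$ of (1.1) in $\mathbb R^8$ and a non-affine real analytic function $g:\mathbb R^7\to\mathbb R$ such that*
$$\{u>0\}=\{(x,y):y>g(x)\},\qquad \partial_yu>0\ \text{ in }\{u>0\}.$$
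*The function $u$ is a global minimizer of the Alt–Caffarelli energy, and $u(RX)/R\to U_+(x)$ locally uniformly as $R\to\infty$.*

**Theorem B.** *Let $f\in C^\infty([0,\infty))$ have compact support, with $f\ge0$, $f(0)=0$ and $f'(0)>0$. There is a positive solution of $\Delta u=f(u)$ in $\mathbb R^8$ that is not one-dimensional and satisfies*
$$\partial_yu>0,\qquad \lim_{y\to-\infty}u(x,y)=0,\qquad\lim_{y\to+\infty}u(x,y)=+\infty\quad\text{for every }x.$$

Adding dummy variables gives examples for all $n\ge8$. Together with [EFY] and [O], this shows that **a non-planar entire free boundary graph exists in $\mathbb R^n$ if and only if $n\ge8$**. The same threshold holds for the solutions in Theorem B. The proofs of Theorems A and B use neither [EFY] nor [O].

### Method

The cone $U_+$ belongs to the family studied in [H, FTW1, FTW2]. We prove everything we need about it directly. It has a positive Jacobi field $J$ of degree $-\gamma$, with $1<\gamma<2$, and our solutions are modeled on $U+yJ$.

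Instead of finding a global pair of barriers, we trap the solution at each scale $R$ between barriers adapted to that scale. We then show that trapping propagates from large scales to smaller ones. The inequality $\gamma>1$ makes the nonlinear errors negligible. The inequality $\gamma<2$ makes the error due to a diffuse interface negligible, so both theorems come from one construction.

Several ideas are borrowed. The guiding analogy is Simon's construction of minimal graphs from cones [S]. The form of our subsolution follows [DJ1]. Barriers whose scale varies along the axis of a cylindrical cone were used in [Sz, ES]. Our linearization is in the spirit of [D2] and uses the half-relaxed limits of [BP].

Apart from standard elliptic theory, we use the following results.

* **(E1)** [AC, CS, V] Global minimizers are Lipschitz viscosity solutions of (1.1), and their class is closed under locally uniform limits. They satisfy $\sup_{B_s(X)}u\ge cs$ for $X\in\overline{\{u>0\}}$.
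* **(E2)** [BCN; CS, Ch. 1] Uniformly bounded nonnegative solutions of $\Delta u=\varepsilon^{-1}f(u/\varepsilon)$ satisfy interior Lipschitz bounds independent of $\varepsilon\in(0,1]$.
* **(E3)** [DJ2, Theorem 1.1] Suppose a minimizer in $B_1\times(-L,L)$ is nondecreasing in the last variable, and its free boundary stays a positive distance from the top and bottom. Then the free boundary is a smooth graph over $B_1$. It is analytic by [KN].

The symbols $\lesssim$, $\gtrsim$, $\approx$ denote inequalities up to positive constants independent of the scale parameters and of $\varepsilon$.

## 2. The cone and its Jacobi fields

Put
$$\pi(\tau)=8-8\tau-\tau^2,\qquad \tau_0=2\sqrt6-4=0.898979\ldots,\qquad N=8+2\tau_0,\qquad c_*^{-2}=4N^2\tau_0(1+\tau_0).$$
Then $\pi(\tau_0)=0$ and $\pi'(\tau_0)=-N$. With $\tau=q^2/p^2$ we have $U=c_*p\,\pi(\tau)$, and we set $\Gamma=\{U>0\}=\{\tau<\tau_0\}$. Direct differentiation gives
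$$\begin{aligned}\Delta(p^a\tau^j)&=p^{a-2}\big[(a-2j)(a-2j+3)\tau^j+4j^2\tau^{j-1}\big],\\ (\partial_p,\partial_q)\big(p^ag(\tau)\big)&=p^{a-1}\big(ag-2\tau g',\,2\sqrt\tau\,g'\big).\end{aligned}\tag{2.1}$$
Hence $U$, $p^{-3}$ and $I:=(2+\tau)/p$ are harmonic in $\{p>0\}$. Also
$$|\nabla U|^2=c_*^2\big[(8+8\tau+3\tau^2)^2+\tau(16+4\tau)^2\big],$$
which equals $1$ at $\tau_0$.

The function $\mathfrak a=(|\nabla U|^2-1)/U$ is therefore smooth in $\{p>0\}$. Define $\mathcal BW=2\nabla U\cdot\nabla W-\mathfrak aW$. Then
$$|\nabla(U+W)|^2-1-\mathfrak a(U+W)=\mathcal BW+|\nabla W|^2.\tag{2.2}$$
A *Jacobi field* is a harmonic function satisfying $\mathcal BW=0$ on $\partial\Gamma\setminus\{0\}$. On this set, (2.1) gives
$$\mathcal B(p^ag)=4c_*\tau_0Np^{a-1}\big[(a+\beta)g-2(1+\tau_0)g'\big],\qquad\beta=\frac{(1+\tau_0)(4+3\tau_0)}{\tau_0(4+\tau_0)}=2.887\ldots$$
In particular,
$$\mathcal B(p^{-3})<0<\mathcal BI\qquad\text{on }\partial\Gamma\setminus\{0\}.\tag{2.3}$$

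Let $\lambda_1<\lambda_2<\cdots$ be the invariant eigenvalues of $-\Delta$ on $\Sigma=\Gamma\cap S^6$ with the Robin condition $\mathcal B=0$. Let $\phi>0$ be the first eigenfunction. The restrictions of $p^{-3}$ and $I$ solve $\Delta_\Sigma v=6v$ and $\Delta_\Sigma v=4v$, respectively. Green's formula and (2.3) give
$$(6+\lambda_1)\int_\Sigma\phi\,p^{-3}=-\tfrac12\int_{\partial\Sigma}\phi\,\mathcal B(p^{-3})>0,\qquad(4+\lambda_1)\int_\Sigma\phi I=-\tfrac12\int_{\partial\Sigma}\phi\,\mathcal BI<0.$$
Thus $\lambda_1=\gamma(\gamma-5)$ for some $\gamma\in(1,2)$, and $J=r^{-\gamma}\phi$ is a positive Jacobi field.

The second invariant eigenfunction vanishes at some $\tau\in(0,\tau_0)$. It is therefore a Dirichlet eigenfunction of a proper subdomain of $\Sigma$. The first Dirichlet eigenvalue of $\Sigma$ is $6$, with eigenfunction $U$, so $\lambda_2>6$.

Since $\phi$ solves an ODE, $J$ extends as a positive harmonic function to a slightly larger cone $\Gamma'=\{p>0,\ \tau\le\tau_1\}$, with $\tau_1>\tau_0$ close to $\tau_0$. Outside $\Gamma'$, we redefine $J$ and $I$ so that they are positive, invariant, homogeneous and smooth on $\mathbb R^7\setminus\{0\}$.

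Fix
$$\sigma=\frac{2-\gamma}4\in\Big(0,\frac14\Big),\qquad m=2+2\sigma.$$
Thus $m-3=2\sigma-1$ and $1-\gamma=4\sigma-1$.

**Lemma 2.1.** *Let $w$ be an invariant $C^2$ Jacobi field on $(\overline\Gamma\times\mathbb R)\cap\{0<r\le\frac12,\ |y|\le\frac12\}$, with $|w|\le r^{-3}$. For every $\theta\in(0,\frac1{16}]$ there is a number $a$, with $|a|\le C$, such that*
$$|w-aJ|\le C(\theta^2+|y|)\theta^{-\gamma}\qquad\text{for }r=\theta,\ |y|\le\tfrac1{16}.$$
*The constant $C$ is independent of $w$ and $\theta$.*

*Proof.* The quotient $\xi=w/J$ solves $\mathcal L\xi:=J^{-2}\operatorname{div}(J^2\nabla\xi)=0$ with the Neumann condition. Functions of $(r,y)$ satisfy this boundary condition, and on them
$$\mathcal L=\partial_r^2+(6-2\gamma)r^{-1}\partial_r+\partial_y^2.$$
We have $|\xi|\lesssim r^{-b}$, where $b=3-\gamma<\min(2,5-2\gamma)$.

For $|y_1|\le\frac14$ and a large constant $A$, the function $S=(y-y_1)^2r^{-b}+A(2-r^{2-b})$ satisfies $\mathcal LS\le0$. Also $\mathcal Lr^{2\gamma-5}=0$. The maximum principle gives $|\xi|\le CS+\delta r^{2\gamma-5}$ for every $\delta>0$. Taking $y=y_1$ and $\delta\to0$, we obtain $|\xi|\le C$ for $|y|\le\frac14$.

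For $|y_1|\le\frac18$, compare $\xi(x,y_1+s)-\xi(x,y_1-s)$ on $0\le s\le\frac18$ with the supersolution $C(r^2+8(s-s^2))$. This gives
$$|\xi(x,y)-\xi(x,0)|\le C(r^2+|y|)\qquad(|y|\le\tfrac14).\tag{2.4}$$

Let $\bar\xi(r,y)$ be the average of $\xi$ over $\Sigma$ with weight $\phi^2$. Then $w^\perp=w-\bar\xi J$ is a Jacobi field orthogonal to $\phi$ for each $(r,y)$. Its $L^2(\Sigma)$ norm $n(r,y)$ is $O(r^{-\gamma})$ for $|y|\le\frac14$. Since $\lambda_2>6$,
$$n_{rr}+6r^{-1}n_r+n_{yy}-6r^{-2}n\ge0\qquad\text{where }n>0.$$
Compare $n$ with $C[(y-y_1)^2r^{-\gamma}+Ar^{2-\gamma}]+\delta r^{-6}$. This is a supersolution for large $A$, because $k^2+5k-6<0$ for $-6<k<1$. We get $n\lesssim r^{2-\gamma}$ for $|y|\le\frac18$. Local elliptic estimates then give $|w^\perp|\lesssim r^{2-\gamma}$ for $r,|y|\le\frac1{16}$. Take $a=\bar\xi(\theta,0)$ and use (2.4). ∎

## 3. Two explicit barriers in $\mathbb R^7$

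For $t>0$ write
$$V_t(x)=t^{1/4}V(t^{-1/4}x),\qquad\ell=\ell_t=(r^4+t)^{1/4},\qquad\mu=\mu_t=t\ell^{-4}.$$

**Proposition 3.1.** *There are continuous invariant functions $V^\pm:\mathbb R^7\to[-\infty,\infty)$, with $V^+(0)>0$ and $V^-(0)=-\infty$, and constants $\kappa_0,C_0>0$, with the following properties. On $\mathcal N_t^\pm=\{V_t^\pm\ge-\kappa_0\ell\}$ the function $V_t^\pm$ is smooth, and:*

* **(V1)** *$|D^iV_t^\pm|\lesssim\ell^{1-i}$, $\ |D^i(t\partial_t)^jV^\pm_t|\lesssim\mu\ell^{1-i}$ for $j\ge1$, and $\pm t\partial_tV_t^\pm\approx\mu\ell$.*
* **(V2)** *$\mp\Delta V_t^\pm\gtrsim\mu/\ell$.*
* **(V3)** *$|\nabla V_t^\pm|\gtrsim1$ where $|V_t^\pm|\le\kappa_0\ell$, and $\pm(1-|\nabla V_t^\pm|^2)\approx\mu$ on $\{V_t^\pm=0\}$.*

*Moreover:*

* **(V4)** *In the region $r\ge C_0t^{1/4}$ we have $\mathcal N_t^\pm\subset\Gamma'$. In the part of $\Gamma'$ in this region, $\pm(V_t^\pm-U)\approx\mu\ell$ and $|D^i(V_t^\pm-U)|\lesssim\mu\ell^{1-i}$.*

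*Proof.* By scaling we may take $t=1$. In this proof, $\kappa>0$ is a small constant.

**The subsolution.** With $\tau=q^2/p^2$, set
$$V^-=U-c_*p^{-3}(1+\tau)^{-\kappa}.$$
By (2.1), $\Delta(p^{-3}g)=p^{-5}[4\tau(1+\tau)g''+(4+10\tau)g']$. Hence
$$\Delta V^-=c_*\kappa\, p^{-5}(1+\tau)^{-\kappa-1}\big(4+(6-4\kappa)\tau\big)>0.$$

The zero set is given by $p^{-4}=\pi(\tau)(1+\tau)^\kappa$, $0\le\tau<\tau_0$. On it, $|\nabla V^-|^2$ is a smooth function of $(\tau,\kappa)$ up to $\tau=\tau_0$, where it equals $1$. For $\kappa=0$ this function is
$$16c_*^2(64-48\tau+24\tau^2+\tau^3),$$
whose derivative is strictly negative on $[0,\tau_0]$. So for small $\kappa$ we have $|\nabla V^-|^2-1\approx\tau_0-\tau\approx p^{-4}$ on the zero set.

Since $V^-\le\min\{U,\ c_*(8r-r^{-3})\}$, we have $p\approx\ell$ and $\tau\le\tau_0+C\kappa_0$ on $\mathcal N_1^-$. The other assertions follow from the formula for $V^-$.

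**The supersolution.** For the rest of this proof put
$$P=(1+p^4)^{1/4},\quad e=P^{-4}\in(0,1],\quad s=\sqrt{1-e},\quad\tau=q^2/P^2,\quad d=\tau_0-\tau,\quad E=e^2-\tfrac23e^3.$$
Define
$$F(e,\tau)=n_1d-n_2d^2,\qquad n_1=N+(2+\tfrac32\tau_0)e+E,\qquad n_2=1+\tfrac34e+4E,$$
and
$$V^+=c_*P\,(F+\kappa ed).$$
Its zero set is $\{\tau=\tau_0\}$. We first verify three inequalities for $\kappa=0$.

*(a) The free boundary condition.* Since $|\nabla P|^2=s^3$, on the zero set we have
$$|\nabla V^+|^2=\Big(\frac{n_1}N\Big)^2\,\frac{1+\tau_0s^3}{1+\tau_0}.$$
We have $n_1/N\le1+.3418e+.1021e^2-.068e^3$, so
$$(n_1/N)^2\le1+.6836e+.3211e^2-.0662e^3-.036e^4-.009e^5.$$
The binomial series gives $s^3\le1-\frac32e+\frac38e^2+\frac18e^3$, so
$$\frac{1+\tau_0s^3}{1+\tau_0}\le1-.7101e+.1776e^2+.0592e^3.$$
The product is at most
$$1-.0265e+.0133e^2+e^3\big(-.1136+.1086e+.0239e^2-.0039e^3-.0037e^4\big).$$
The expression in parentheses is increasing on $[0,1]$ and equals $.0113$ at $e=1$. Therefore
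$$|\nabla V^+|^2\le1-.0019\,e\qquad\text{on the zero set}.\tag{3.1}$$

*(b) The Laplacian.* We have
$$\Delta_{x'}P^{-k}=sP^{-k-2}[k(k-3)-k(k+4)e],\qquad\Delta_{x''}q^{2j}=4j^2q^{2j-2},$$
and $Pe^i\tau^j=P^{-k}q^{2j}$ with $k=4i+2j-1$. Put $A=6-4\tau_0$, $w_0=33\tau_0-32$ and $w_1=8\tau_0-1$. Then
$$F=8-8\tau-\tau^2+e\big(A-2\tau-\tfrac34\tau^2\big)+E\,(w_0+w_1\tau-4\tau^2).$$
It follows that $P\Delta(PF)=s\mathcal X-\mathcal Y$, where
$$\begin{aligned}\mathcal Y={}&32+16\tau+e(8+12\tau)+E(64\tau-4w_1),\\ \mathcal X={}&32+16\tau+e(24+20\tau)+e^2\big(-21A+28w_0+(90+54w_1)\tau-\tfrac{1177}4\tau^2\big)\\&+e^3\big(-\tfrac{407}3w_0-\tfrac{611}3w_1\tau+1140\tau^2\big)+e^4\big(110w_0+\tfrac{442}3w_1\tau-760\tau^2\big).\end{aligned}$$

For $e<1$, expand $1/s=\sum c_ke^k$ with $c_k=4^{-k}\binom{2k}k$, and write $\mathcal Y/s-\mathcal X=\sum Z_k(\tau)e^k$. Then $Z_0=Z_1=0$. For $k\ge5$,
$$Z_k=c_k(32+16\tau)+c_{k-1}(8+12\tau)+(c_{k-2}-\tfrac23c_{k-3})(64\tau-4w_1)>0,$$
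because $0\le c_{k-2}-\frac23c_{k-3}\le\frac13c_{k-2}\le\frac12c_k$ and $4w_1<25$. The remaining terms, with coefficients rounded to three decimals, are
$$\begin{aligned}Z_2&=107.061-348.359\tau+294.25\tau^2,\\ Z_3&=-299.474+1259.904\tau-1140\tau^2,\\ Z_4&=266.922-901.472\tau+760\tau^2.\end{aligned}$$
Write
$$Z_2+Z_3e+Z_4e^2=B_0(1-e)^2+2B_1e(1-e)+B_2e^2.$$
Here $B_0=Z_2$, and
$$B_1=-42.676+281.593\tau-275.75\tau^2,\qquad B_2=74.510+10.073\tau-85.75\tau^2.$$
The functions $B_1,B_2$ are concave, and $B_0$ has its minimum $3.95\ldots$ at $\tau=.59\ldots$. Evaluating at the endpoints gives the following lower bounds.

| range of $\tau$ | $B_0\ge$ | $B_1\ge$ | $B_2\ge$ |
|---|---|---|---|
| $[0,\,.2]$ | $49$ | $-43$ | $73$ |
| $[.2,\,.8]$ | $3$ | $2$ | $27$ |
| $[.8,\,.9]$ | $16$ | $-13$ | $14$ |

In each row $B_1>-\min(B_0,B_2)$, so $Z_2+Z_3e+Z_4e^2\ge c>0$. Thus $s\mathcal X-\mathcal Y\le-cse^2$. At $e=1$ we have $s\mathcal X-\mathcal Y=-\mathcal Y<0$. By continuity, with a smaller $c$,
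$$P\Delta(PF)\le-ce^2\qquad(0\le\tau\le\tau_0).\tag{3.2}$$

*(c) Monotonicity under dilation.* At $t=1$,
$$4t\partial_tV_t^+=c_*eP\,\big[F-2\tau F_\tau+4(1-e)F_e\big].$$
Use $0\le E\le\frac13$ and $0\le E'\le\frac12$. On the rectangle $[0,1]\times[0,\tau_0]$ they give $-F_\tau=n_1-2n_2d>4$ and $F_e=d(n_1'-n_2'd)\ge0$. Hence $F\ge4d$, and the bracket is strictly positive on the rectangle.

Now take $\kappa>0$ small. Then (c) persists, and so does (3.1) with a smaller constant. Since
$$P\Delta(Ped)=-e(4+10s\tau)+O(e^2),$$
inequality (3.2) gives $P\Delta V^+\le-4c_*\kappa e$ for $0\le\tau\le\tau_0$.

Both $e^{-1}P\Delta V^+$ and the bracket in (c) are continuous in $(e,\tau)$ up to $e=0$. Their signs therefore persist for $\tau$ slightly larger than $\tau_0$. For $\tau>\tau_0$ we have $F\le-N(\tau-\tau_0)$. So on $\mathcal N_1^+$ we have $\tau\le\tau_0+C\kappa_0$ and $P\approx\ell$. This proves (V1)–(V3) for small $\kappa_0$; the upper bounds follow by differentiation.

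Finally, $V_t^+\to U$ in $\{p>0\}$ as $t\to0$. Integrating $\partial_tV_t^+$ gives (V4), provided $\tau_1$ is close enough to $\tau_0$ and $\kappa_0$ is then chosen small. ∎

## 4. A comparison principle uniform in $\varepsilon$

After a dilation we may assume $2\int_0^\infty f=1$. For $0<\varepsilon\le1$, an *$\varepsilon$-solution* is a nonnegative classical solution of $\Delta u=\varepsilon^{-1}f(u/\varepsilon)$. A *$0$-solution* is a viscosity solution of (1.1).

Let $h:\mathbb R\to(0,\infty)$ solve $h'=(2\int_0^hf)^{1/2}$. Then $h''=f(h)$, the function $h$ decays exponentially at $-\infty$, and $h'=1$ near $+\infty$. Since $\int h'h''=\frac12$, we can translate $h$ so that
$$\int_{\mathbb R}s\,h'(s)h''(s)\,ds=0.\tag{4.1}$$

Let $\zeta$ be smooth and nondecreasing, zero on $(-\infty,-2]$, positive on $(-2,\infty)$, and equal to $1$ on $[-1,\infty)$. At a large scale $R$ put
$$D=\log^2R,\qquad\omega=R^{-10},\qquad H(s)=\varepsilon\,h\Big(\frac s\varepsilon\Big)\zeta\Big(\frac s{\varepsilon D}\Big).$$
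For $\varepsilon=0$ put $H(s)=s_+$. Given an $\varepsilon$-solution $u$ and functions $\Phi,\Phi'$ with values in $[-\infty,\infty)$, write

* $u\prec\Phi$ if $u\le H(\Phi)+\varepsilon\omega$;
* $u\succ\Phi$ if $u\ge H(\Phi)-\varepsilon\omega$;
* $\Phi\preccurlyeq\Phi'$ if $\max(\Phi,-2D)\le\max(\Phi',-2D)$.

The last relation implies $H(\Phi)\le H(\Phi')$. For fixed $\theta\in(0,1)$ and large $R$, the relations $\prec$ and $\succ$ at scale $R$ imply the same relations at scale $\theta R$. Indeed, the change in $H$ is $O(\varepsilon e^{-c\log^2R})$, which is smaller than the increase in $\varepsilon\omega$.

**Definition 4.1.** Let $\Omega$ be a bounded open subset of $\mathbb R^7$ or $\mathbb R^8$, and let $M\ge1$. *Gauges* at scale $R$ are positive functions $\ell,\mu$ on $\overline\Omega$ satisfying
$$R^{-3}\le\mu\le M,\qquad\mu\ell^2\ge R^\sigma.$$
A continuous function $\Phi$ with values in $[-\infty,\infty)$ is an *upper* $(+)$ or *lower* $(-)$ *barrier* with constant $M$ if the following holds. For each $X\in\overline\Omega$ with $\Phi(X)\ge-5D$, put $\ell=\ell(X)$ and $\mu=\mu(X)$. Then $\Phi$ is smooth in $B_{\ell/M}(X)$, and in this ball

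* $|D^i\Phi|\le M\ell^{1-i}$ for $1\le i\le4$, and $\pm\Delta\Phi<0$;
* $|\nabla\Phi|\ge1/M$ where $|\Phi|\le5D$;
* $\mu/M\le\pm(1-|\nabla\Phi|^2)\le M\mu$ where $\Phi=0$.

**Lemma 4.2 (sliding).** *Fix $M$ and $\delta>0$. The following holds for all sufficiently large $R$ and all $\varepsilon\in[0,1]$. Let $u\in C(\overline\Omega)$ be an $\varepsilon$-solution in $\Omega$. Let $\Phi_s$, $0\le s\le1$, be upper barriers with constant $M$ and gauges $\ell_s,\mu_s$. Assume they depend continuously on $s$, as do their derivatives where $\Phi_s\ge-5D$. Suppose that*
$$u\prec\Phi_1-\delta\mu_1\ell_1\ \text{ in }\overline\Omega,\qquad u\prec\Phi_s-\delta\mu_s\ell_s\ \text{ on }\partial\Omega\ \text{ for all }s.$$
*If $\varepsilon=0$, assume the second condition in a relative neighborhood of $\partial\Omega$. Then $u\prec\Phi_0+\delta\mu_0\ell_0$ in $\overline\Omega$.*

*The same holds for lower barriers, with $\succ$ in place of $\prec$ and $-\delta$ in place of $\delta$.*

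*Proof.* **The case $\varepsilon=0$.** For upper barriers, $u<\Phi_1$ on the compact set $\overline{\{u>0\}}$. Decrease $s$. A first contact between $u$ and $\Phi_s$ on this set cannot occur on $\partial\Omega$. It cannot occur where $u>0$, since $\Delta\Phi_s<0$. It cannot occur on the free boundary, since $0<|\nabla\Phi_s|<1$ there. For lower barriers, argue in the same way with the inequality $u>\Phi_s$ on $\{\Phi_s\ge0\}$.

**The case $\varepsilon>0$.** Rescaling to $\varepsilon=1$ replaces $\ell$ by $\ell/\varepsilon$ and preserves all hypotheses. So let $\varepsilon=1$.

Choose $T>2$ such that $f=0$ on $[h(T-2),\infty)$, and put $b=h''/h'$. The function $b$ is nonnegative, bounded and Lipschitz. It vanishes on $[T-2,\infty)$ and tends to $\sqrt{f'(0)}$ at $-\infty$. For any $\Psi$,
$$\Delta h(\Psi)-f(h(\Psi))=h'(\Psi)\,\mathcal Q[\Psi],\qquad\mathcal Q[\Psi]=\Delta\Psi+b(\Psi)(|\nabla\Psi|^2-1).$$

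We use two correctors. Define $k$ by $k=0$ on $[T-2,\infty)$ and
$$k'(s)=h'(s)^{-2}\int_s^\infty z\,h'(z)h''(z)\,dz.$$
Then
$$k''+2bk'+sb=0.\tag{4.2}$$
By (4.1), the integral also equals $-\int_{-\infty}^s z\,h'h''\,dz$. Hence $k,k',k''$ grow at most polynomially at $-\infty$.

Next choose $j\in C^2(\mathbb R)$ with $j=0$ on $[T+1,\infty)$, with $j''$ bounded and negative on $(-\infty,T+1)$, and with $j$ a negative multiple of $(T+1-s)^3$ on $[T,T+1]$. We require $\sup|j'|$ to be small in terms of $M$.

Given a barrier $\Phi$, define on $\{|\Phi|\le4D\}$
$$G=|\nabla\Phi|^2,\qquad a=\frac{\nabla\Phi\cdot\nabla G}G,\qquad\nu=1-G+a\Phi,\qquad\Psi=\Phi+a\,k(\Phi)+\nu\,j(\Phi).$$
Set $\Psi=\Phi$ where $\Phi>4D$. On $\{|\Phi|\le4D\}$ we have
$$|D^ia|\lesssim\ell^{-1-i}\ \ (i\le2),\qquad|D^i\nu|\lesssim\ell^{-i}\ \ (i=1,2),\qquad\nabla\Phi\cdot\nabla\nu=\Phi\,\nabla\Phi\cdot\nabla a.\tag{4.3}$$
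The gauge conditions imply $D^C(\ell^{-2}+\mu/\ell)=o(\mu)$ as $R\to\infty$, for every fixed $C$.

Follow a gradient line of $\Phi$ to the zero set, where $\nu=1-G$. By (4.3), $\nu$ changes along the way by $O(D^2\ell^{-2})$. Hence $\pm\nu\approx\mu$, and consequently
$$|\Psi-\Phi|=o(\mu\ell).\tag{4.4}$$

Put $\Lambda=1+ak'+\nu j'\in[\frac12,2]$. Differentiating and using (4.3), we find
$$\begin{aligned}|\nabla\Psi|^2&=\Lambda^2G+o(\mu)=(1+\nu j')^2(1-\nu)+a(\Phi+2k')+o(\mu),\\ \Delta\Psi&=\Lambda\Delta\Phi+ak''+\nu j''G+o(\mu).\end{aligned}$$
Also $b(\Psi)-b(\Phi)=O(D^C(\mu+\ell^{-1}))$. The terms linear in $a$ therefore cancel by (4.2), leaving
$$\mathcal Q[\Psi]=\Lambda\Delta\Phi-\nu\big(|j''|G+\Theta\,b(\Psi)\big)+o(\mu),\qquad\Theta=1-(2j'+\nu j'^2)(1-\nu)\ge\tfrac12.$$
For $\Phi\le0$ we have $\Psi\le\frac34\Phi+C$. So $b(\Psi)\gtrsim1$ when $\Phi$ is below a large negative constant, and $|j''|\gtrsim1$ from that constant up to $T$. Thus
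$$\mp\mathcal Q[\Psi]\gtrsim\mu\qquad\text{where }-4D\le\Phi\le T.\tag{4.5}$$
On $[T,T+1]$ we have $k=0$ and $|j|+|j'|\lesssim|j''|$. There (4.3) gives $\Delta\Psi=\Lambda\Delta\Phi+j''(\nu G+O(\ell^{-2}))$. Hence
$$\pm\Delta\Psi<0\qquad\text{where }\Phi\ge T.\tag{4.6}$$

For $\omega'\in(\omega,2\omega)$, put $S=H(\Psi)\pm\omega'$ where $\Phi\ge-4D$, and $S=\pm\omega'$ elsewhere. This function is $C^2$, because $H(\Psi)=0$ near $\{\Phi=-4D\}$. We claim that
$$\pm\big(\Delta S-f(S)\big)<0\qquad\text{wherever }S\ge0.\tag{4.7}$$
There are three cases.

* If $\Phi\ge T$, then $f(S)=0$ and $\Delta S=\Delta\Psi$. Use (4.6).
* If $-4D\le\Phi\le T$ and $\Psi\ge-D$, then $H(\Psi)=h(\Psi)$, and we use (4.5). When $h(\Psi)$ is small, $f$ is increasing, so the shift by $\pm\omega'$ has the favorable sign. Otherwise $h'(\Psi)\gtrsim1$, and the shift causes an error $O(\omega)=o(\mu)$.
* In the remaining region, $H(\Psi)$ and $\Delta S$ are $O(e^{-cD})=o(\omega)$. For an upper barrier, $f(S)\gtrsim\omega$. For a lower barrier, $S<0$.

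This proves (4.7). Apply the construction to each $\Phi_s$. By (4.4) and the hypotheses, $\pm(S_1-u)>0$ in $\overline\Omega$, and $\pm(S_s-u)>0$ on $\partial\Omega$. By (4.7) there is no first interior contact. Hence $\pm(S_0-u)>0$. Let $\omega'\downarrow\omega$ and use (4.4) again. ∎

## 5. Two families of barriers

Unless stated otherwise, $\ell=\ell_t$ and $\mu=\mu_t$ are now as in Section 3. Let $\chi_t(x)=\chi(r^4/t)$, where $\chi$ is smooth, $0\le\chi\le1$, $\chi=0$ on $[0,1]$, and $\chi=1$ on $[2,\infty)$.

We begin with a perturbation estimate. Suppose $|D^iW|\lesssim\eta\ell^{1-i}$ for $i\le4$, where $\eta$ is small and is a constant multiple of a power of $\ell$. By (V3), each zero of $V_t^\pm+W$ lies within $O(\eta\ell)$ of a zero of $V_t^\pm$. Fix a large constant $C_1\ge\max(C_0,2)$.

In the *inner region* $r\le C_1t^{1/4}$ we have $\mu\approx1$. So (V2) and (V3) persist for $V_t^\pm+W$ when $\eta$ is small enough.

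In the *outer region* $r\ge C_1t^{1/4}$, the function $|\nabla V_t^\pm|^2-1-\mathfrak aV_t^\pm$ has gradient $O(\mu/\ell)$, by (2.2) and (V4). At a zero of $V_t^\pm+W$ we therefore have
$$\pm\big(1-|\nabla_x(V_t^\pm+W)|^2\big)=\mu'\mp\mathcal BW+O(\eta\mu+\eta^2),\qquad\mu'\approx\mu.\tag{5.1}$$
Such a zero lies within $O((\eta+\mu)\ell)$ of $\partial\Gamma$.

**Lemma 5.1.** *There is $\eta_0\in(0,1)$ such that, for $0\le\alpha\le\eta_0t^{1/2}$, the functions*
$$Z^\pm_{t,\alpha}=V_t^\pm\mp\alpha\chi_tI$$
*are upper and lower barriers in $\mathbb R^7$, with gauges $\ell$ and $\mu+\alpha\ell^{-2}$ and a fixed constant $M$. This holds at any large scale, on any set where these gauges satisfy the conditions of Definition 4.1.*

*Proof.* Here $\eta=\alpha\ell^{-2}\le\eta_0$. In the outer part of $\mathcal N_t^\pm$ the perturbation is harmonic. By (2.3), $\mp\mathcal BW=\alpha\mathcal BI\approx\eta$ at the zeros in the outer region, provided $C_1$ is large and $\eta_0$ is small. So the right side of (5.1) is comparable to $\mu+\eta$. ∎

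Fix $K\ge1$ so large that $V_K^+\ge2$ and $V_K^-\le-2$ on the unit ball. Define
$$\Phi^\pm_{t,y_0}(x,y)=V_t^\pm(x)+(y-y_0)\chi_t(x)J(x).$$

**Lemma 5.2.** *There are $c_0,\kappa\in(0,1)$ and $M$ such that the following holds at all large scales $\rho$, in the range*
$$r\le2\rho,\qquad|y-y_0|\le\rho\log^2\rho,\qquad\rho^m/16\le t,t'\le8K\rho^4.$$

*(i) We have $\pm t\partial_t\Phi^\pm_{t,y_0}\approx\mu\ell$ wherever $\Phi^\pm_{t,y_0}\ge-\kappa_0\ell/2$. If $t'\ge2t$, then*
$$\Phi^+_{t,y_0}+c_0\mu_t\ell_t\preccurlyeq\Phi^+_{t',y_0}-c_0\mu_{t'}\ell_{t'},\qquad\Phi^-_{t',y_0}+c_0\mu_{t'}\ell_{t'}\preccurlyeq\Phi^-_{t,y_0}-c_0\mu_t\ell_t.\tag{5.2}$$

*(ii) Suppose $t=t(y)$ satisfies $|t^{(i)}|\le(\kappa/\rho)^it$ for $1\le i\le4$. Then $\Phi^\pm_{t(y),y_0}$ are upper and lower barriers with constant $M$ and gauges $\ell_{t(y)},\mu_{t(y)}$.*

*Proof.* In this range $\rho^{m/4}\lesssim\ell\lesssim\rho$ and $\mu\ell^2\gtrsim\rho^{m-2}=\rho^{2\sigma}$. So the gauge conditions hold. The perturbation $W=(y-y_0)\chi_tJ$ has size $\eta=\rho(\log^2\rho)\ell^{-1-\gamma}$. Since $\gamma>1$ and $m>2$,
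$$\eta\to0,\qquad\frac{\eta^2}\mu=\frac{\rho^2(\log^4\rho)\,\ell^{2-2\gamma}}t\to0\tag{5.3}$$
uniformly as $\rho\to\infty$.

(i) The term $t\partial_tW$ is $O(\eta\ell)$ and is supported where $\mu\approx1$. So the first assertion follows from (V1).

To prove (5.2), we need only consider points where the left side exceeds $-2D$. Integrate the first assertion in $t$, starting from the parameter on the left side. The function increases along this path. For small $c_0$ it remains in the region where the first assertion applies. The intervals $[t,\sqrt2\,t]$ and $[t'/\sqrt2,t']$ contribute at least $c\mu_t\ell_t$ and $c\mu_{t'}\ell_{t'}$, respectively.

(ii) By (V1) and $\ell\lesssim\rho$,
$$|\partial_y^2V_{t(y)}^\pm|\lesssim\kappa^2\mu/\ell,\qquad|\partial_y\Phi^\pm_{t(y),y_0}|^2\lesssim\kappa^2\mu^2+\eta^2.$$
The inner region is covered by the perturbation estimate. In the outer part of $\mathcal N_t^\pm$, the function $W$ is harmonic in $(x,y)$. Since $\mathcal BJ=0$ on $\partial\Gamma$, we have $\mathcal BW=O(\eta(\eta+\mu))$ in (5.1). By (5.3), all these errors are absorbed by (V2) and (V3) if $\kappa$ is small and $\rho$ is large. ∎

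The proof of (5.2) also applies to $V_t^\pm$ itself whenever $t^{1/4}\gg D$.

## 6. Propagation from large to small scales

We say that $u$ is **trapped at $(R,y_0)$** if, at scale $R$,
$$u\succ\Phi^-_{R^m,y_0}\quad\text{and}\quad u\prec\Phi^+_{R^m,y_0}\qquad\text{in }\{r\le R,\ |y-y_0|\le R\}.$$

The next lemma shows that information on the side of a tube controls the solution all the way to the axis $x=0$.

**Lemma 6.1.** *There is $\delta_0>0$ such that the following holds at all large scales $\rho$, for all $\varepsilon\in(0,1]$. Let $\rho^m\le t_1\le K\rho^4$, and define $L>0$ by $\cosh(\kappa L/\rho)=8t_1/\rho^m$. Let $u$ be an $\varepsilon$-solution, continuous up to the boundary, in the tube $\mathcal T=\{r\le\rho,\ |y-y_0|\le L\}$. Suppose that*
$$u\succ\Phi^-_{t_1,y_0},\qquad u\prec\Phi^+_{t_1,y_0}\qquad\text{in }\mathcal T,\tag{6.1}$$
*and that on $\mathcal T\cap\{r=\rho\}$,*
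$$u\succ U+(y-y_0)J-\delta_0\rho^{m-3},\qquad u\prec U+(y-y_0)J+\delta_0\rho^{m-3}.\tag{6.2}$$
*Then $u$ is trapped at $(\rho,y_0)$.*

*Proof.* Note that $\rho\le L\lesssim\rho\log\rho$. Consider the barriers of Lemma 5.2(ii) with
$$t(y)=\tfrac14\rho^m\cosh\big(\kappa(y-y_0)/\rho\big)+s,\qquad0\le s\le2t_1.$$
We check the hypotheses of Lemma 4.2 with $\delta=c_0$.

When $s=2t_1$, we have $t(y)\ge2t_1$ throughout $\mathcal T$. The same inequality holds on the two ends of $\mathcal T$ for every $s$. In both cases (6.1) and (5.2) give what is needed.

On $r=\rho$, (V4) gives, for small $\delta_0$,
$$U+(y-y_0)J+\delta_0\rho^{m-3}\preccurlyeq\Phi^+_{\rho^m/8,y_0},\qquad \Phi^-_{\rho^m/8,y_0}\preccurlyeq U+(y-y_0)J-\delta_0\rho^{m-3}.$$
Since $t(y)\ge\rho^m/4$, we can use (6.2) and (5.2) there.

Now slide to $s=0$. For $|y-y_0|\le\rho$ we then have $t(y)\le\rho^m/2$. A final use of (5.2) proves the lemma. ∎

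**Proposition 6.2.** *There are $\theta\in(0,1)$, $C_2$ and $R_0$ with the following property. Let $\varepsilon\in(0,1]$ and $R\ge R_0$. If an invariant $\varepsilon$-solution is trapped at $(R,y_0)$, then it is trapped at $(\theta R,y_0')$ for some $y_0'$ with $|y_0'-y_0|\le C_2R^{1-2\sigma}$.*

*Proof.* The constants $\theta$ and $C_2$ are chosen in Step 4, independently of the solutions. It suffices to consider any sequence of invariant $\varepsilon_k$-solutions $u_k$ trapped at $(R_k,0)$, with $R_k\to\infty$, and prove the conclusion along a subsequence. Write $R=R_k$.

**Step 1: half-relaxed limits.** Define
$$v_k^\flat=\inf\{s:u_k\le H(s)+\varepsilon_k\omega\},\qquad v_k^\sharp=\sup\{s:u_k\ge H(s)-\varepsilon_k\omega\}.$$
Then $u_k\prec\Phi$ is equivalent to $v_k^\flat\le\Phi$, and $u_k\succ\Phi$ is equivalent to $v_k^\sharp\ge\Phi$. On $(\Gamma'\times\mathbb R)\cap\{0<r<1,\ |y|<1\}$ put
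$$w_k^\flat(X)=R^{3-m}(v_k^\flat-U-yJ)(RX),\qquad w_k^\sharp(X)=R^{3-m}(v_k^\sharp-U-yJ)(RX).$$

On compact subsets of the open cone $\Gamma\times\mathbb R$, trapping gives $u_k(RX)\gtrsim R$. There $w_k^\flat$ and $w_k^\sharp$ are harmonic, differ by $o(1)$, and are bounded by $Cr^{-3}$. Pass to a subsequence along which both converge to a harmonic function $w$. Define
$$w^*(X)=\limsup_{k\to\infty,\ X'\to X}w_k^\flat(X'),\qquad w_*(X)=\liminf_{k\to\infty,\ X'\to X}w_k^\sharp(X').$$
Both equal $w$ in the open cone. By (V4), on the closed cone they satisfy
$$-Cr^{-3}\le w_*\le w^*\le Cr^{-3}.$$
Outside the closed cone, $w^*=-\infty$ by trapping, and $w_*=+\infty$ because $v_k^\sharp\ge-2D$.

**Step 2: the boundary condition.** We claim that no smooth $\psi$ with $\Delta\psi(X_0)<0$ and $\mathcal B\psi(X_0)<0$ touches $w^*$ from above at a point $X_0\in\partial\Gamma\times\mathbb R$.

Suppose one does. Adding a small quadratic, we make the contact strict. Choose a small ball $B$ about $X_0$, and then a small $s_0>0$, such that $w^*\le\psi-3s_0$ on $\partial B$. We may also assume that $\Delta\psi<0$ and $\mathcal B(\psi+s)<0$ near $\overline B$ for $|s|\le s_0$. On $RB$ consider
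$$\Phi_s=U+yJ+R^{m-3}\big(\psi(X/R)+s\big).$$
By (2.2), on its zero set
$$|\nabla\Phi_s|^2-1=R^{m-4}\big(\mathcal B(\psi+s)(X/R)+o(1)\big).$$
Here we used that the contribution of $yJ$ alone is $O(R^{-2\gamma}+R^{m-4-\gamma})=o(R^{m-4})$.

Thus the $\Phi_s$ are upper barriers with gauges $\ell=R$ and $\mu=R^{m-4}$, and with a constant independent of $k$. For large $k$, Lemma 4.2 with $\delta=s_0/2$ lets us slide from $s=s_0$ to $s=-s_0$. We get $w_k^\flat\le\psi-s_0/2$ in $B$, contradicting $w^*(X_0)=\psi(X_0)$.

In the same way, no smooth $\psi$ with $\Delta\psi(X_0)>0$ and $\mathcal B\psi(X_0)>0$ touches $w_*$ from below at $X_0$.

**Step 3: the two limits agree.** Put $\xi^*=w^*/J$ and $\xi_*=w_*/J$. Let $\vartheta=\arctan(q/p)$, with value $\vartheta_0$ on $\partial\Gamma$, and let $\varpi=\phi^2\cos^4\vartheta\sin\vartheta$. Near the boundary use the coordinate $z=\int_\vartheta^{\vartheta_0}\varpi^{-1}$. On invariant functions, the operator from Lemma 2.1 is
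$$\mathcal L=\partial_r^2+(6-2\gamma)r^{-1}\partial_r+\partial_y^2+r^{-2}\varpi^{-2}\partial_z^2.$$
On $z=0$, the quantity $\mathcal B(J\psi)$ is a positive multiple of $\partial_z\psi$. Reflect $\xi^*$, $\xi_*$ and the coefficients evenly in $z$. The reflected coefficients are Lipschitz.

The reflected $\xi^*$ is a viscosity subsolution. To see this, suppose that $\psi$, with $\mathcal L\psi<0$, touches it strictly from above at a point of $\{z=0\}$. We may replace $\psi$ by its even part. For small $\delta>0$, the function $\xi^*-(\psi-\delta z)$ has a nearby local maximum in $\{z\ge0\}$. This is impossible if $z>0$, by the equation, and impossible if $z=0$, by Step 2. Likewise, $\xi_*$ is a supersolution.

Take a small ball in the variables $(r,y,z)$ centered on $\{z=0\}$, and let $\mathcal P$ be its Poisson operator for $\mathcal L$. Comparing with classical solutions, and approximating the semicontinuous boundary values monotonically, we obtain
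$$\xi^*\le\mathcal P\xi^*,\qquad\xi_*\ge\mathcal P\xi_*.$$
The two boundary values differ only on the equator. The equator has zero $\mathcal L$-harmonic measure, because the coefficients are Lipschitz. Hence $\xi^*=\xi_*$ is a $C^2$ solution, even in $z$. Therefore $w^*=w_*=w$ is a classical Jacobi field up to the boundary.

**Step 4: recentering.** Apply Lemma 2.1 to $w$. It gives $|a|\le C$, with $C$ independent of $\theta$. Put $\rho=\theta R$ and
$$y_0'=-aR^{m-3+\gamma}=-aR^{1-2\sigma}.$$
This fixes $C_2$.

For $r\le R$ and $R^m\le t\le R^4$ we have $|y_0'|\chi_tJ\lesssim R^m\ell_t^{-3}$. Move $(t,y_0)$ linearly from $(R^m,0)$ to $(t_1,y_0')$, where $t_1=C_3R^m$. By Lemma 5.2(i), if $C_3$ is a large constant independent of $\theta$, then $\Phi^+$ increases and $\Phi^-$ decreases along this path wherever they exceed $-2D$. Thus (6.1) holds with center $y_0'$ throughout $\{r\le R,\ |y|\le R\}$.

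For this $t_1$, the length $L$ in Lemma 6.1 satisfies $L/R\le C\theta\log(1/\theta)$, and $L/R$ does not depend on $k$. For small $\theta$, Lemma 2.1 gives
$$|w-aJ|\le C\theta^{1-\gamma}\log(1/\theta)\qquad\text{on }\{r=\theta,\ |y|\le L/R+\theta\}.$$
Since $1-\gamma>m-3$, we can fix $\theta$ so small that the right side is at most $\frac12\delta_0\theta^{m-3}$.

By Steps 1 and 3 and compactness, for large $k$ we have
$$w_k^\flat\le aJ+\delta_0\theta^{m-3},\qquad w_k^\sharp\ge aJ-\delta_0\theta^{m-3}$$
on the part of this set in $\Gamma'\times\mathbb R$. Since $y_0'=o(R)$, rescaling gives (6.2) with center $y_0'$. Outside $\Gamma'\times\mathbb R$, (6.2) is immediate, because there $0\le u_k\le\varepsilon_k\omega$ and $U\le-c\rho$.

These relations pass from scale $R$ to scale $\rho$. Lemma 6.1 completes the proof. ∎

Put $R_j=R_0\theta^{-j}$.

**Proposition 6.3.** *For every $\varepsilon\in(0,1]$ there is an invariant $\varepsilon$-solution $u$ in $\mathbb R^8$, nondecreasing in $y$, such that for some sequence $y_j$,*
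$$u\text{ is trapped at }(R_j,y_j),\qquad|y_j|\le CR_j^{1-2\sigma}\qquad\text{for all }j\ge0.\tag{6.3}$$
*The constant $C$ is independent of $\varepsilon$.*

*Proof.* Take $\rho=R_n$ with $n$ large, $t_1=K\rho^4$, and $L$ as in Lemma 6.1. On the boundary of $B_\rho\times\mathbb R$ prescribe the data $H(U+\bar yJ)$, where $\bar y=\max(-L,\min(y,L))$. These data are invariant, nondecreasing in $y$, and take values in $[0,\rho]$.

Let $f_\varepsilon(v)=\varepsilon^{-1}f(v/\varepsilon)$ and $\Lambda=\|f_\varepsilon'\|_\infty$. Starting from $v_0=0$, let $v_{i+1}$ be the bounded solution of
$$(-\Delta+\Lambda)v_{i+1}=\Lambda v_i-f_\varepsilon(v_i)$$
with these data. By the maximum principle, the $v_i$ increase with $i$, lie in $[0,\rho]$, and are invariant and nondecreasing in $y$. Their limit $u^{(n)}$ is an $\varepsilon$-solution with the same properties and the same boundary data.

For $y_0=0$, condition (6.2) holds by construction. Condition (6.1) holds by the choice of $K$, since $\chi_{t_1}=0$ in $B_\rho$. Hence $u^{(n)}$ is trapped at $(R_n,0)$.

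Iterating Proposition 6.2 gives trapping at $(R_j,y_j)$ for $0\le j\le n$, with $|y_{j-1}-y_j|\le C_2R_j^{1-2\sigma}$. Translate in $y$ so that $y_0=0$. Summing a geometric series gives the bound on $y_j$ in (6.3).

Trapping bounds the translated $u^{(n)}$ locally uniformly. Let $n\to\infty$, using elliptic estimates and a diagonal subsequence along which each center converges. ∎

Since $y_j=o(R_j)$ and $m<4$, property (6.3) and (V4) imply
$$u(RX)/R\to U_+(x)\quad\text{locally uniformly as }R\to\infty.\tag{6.4}$$

## 7. The limits as $y\to\pm\infty$

The next proposition ensures that the level sets are graphs over all of $\mathbb R^7$.

**Proposition 7.1.** *Let $\varepsilon\in[0,1]$. Let $u$ be an $\varepsilon$-solution in $\mathbb R^8$ that is nondecreasing in $y$ and satisfies (6.3). If $\varepsilon=0$, assume also that $u$ is a global minimizer. Then $u(\cdot,y)\to0$ as $y\to-\infty$ and $u(\cdot,y)\to+\infty$ as $y\to+\infty$, locally uniformly.*

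*Proof.* Let $w_\pm=\lim_{y\to\pm\infty}u(\cdot,y)$. The function $w_-$ is an $\varepsilon$-solution in $\mathbb R^7$. Either $w_+\equiv+\infty$, or $w_+$ is also an $\varepsilon$-solution. This follows from Harnack's inequality if $\varepsilon>0$, since $\Delta u$ is bounded, and from (E1) if $\varepsilon=0$.

We first show that $w_-\equiv0$. All relations below are at a large scale $R=R_j$. Evaluating (6.3) at $y=y_j-R$ gives $w_-\prec V^+_{R^m}-R\chi_{R^m}J$. Hence
$$w_-\prec V^+_{R^m}\ \text{ in }\overline B_R,\qquad w_-\prec U-cR^{4\sigma-1}\ \text{ for }R/2\le r\le R.\tag{7.1}$$

*First sliding.* Put $\lambda=\eta_0^{-1/2}R^\sigma$. In $B_R$, use the barriers $Z^+_{t,\alpha}$ of Lemma 5.1 along the following path. First keep $t=2R^m$ and increase $\alpha$ from $0$ to $R^{2\sigma}$. Then keep $\alpha=R^{2\sigma}$ and decrease $t$ to $\lambda^4$.

Along this path $\alpha\le\eta_0t^{1/2}$ and $(\mu+\alpha\ell^{-2})\ell^2\gtrsim R^{2\sigma}$, so the gauges are admissible. On $\Gamma'\cap\{R/2\le r\le R\}$, both $Z^+_{t,\alpha}-U$ and the product of the gauges are $O(R^{2\sigma-1})$. Thus (7.1), together with (5.2) for $V^+_t$, gives the hypotheses of Lemma 4.2. At the end of the path the product of the gauges is at most $2\lambda$. For any fixed small $\delta>0$ and large $R$, we obtain
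$$w_-\prec\lambda Z^+_{1,\eta_0}(x/\lambda)+2\delta\lambda\qquad\text{in }\overline B_R.$$

For large $r$ in $\Gamma'$ we have $Z^+_{1,\eta_0}\le U+Cr^{-3}-c\eta_0r^{-1}$. Choose a large constant $A\ge4C_0$, and then $\delta$ small. For some small constant $c_1>0$ it follows that
$$w_-\prec V^+_{\lambda^4}+c_0\mu_{\lambda^4}\ell_{\lambda^4}\ \text{ in }\overline B_{2A\lambda},\qquad w_-\prec U-c_1\lambda\ \text{ for }A\lambda\le r\le2A\lambda.\tag{7.2}$$

*Second sliding.* Choose constants $0<c_3\ll c_2\ll c_1$. In $B_{2A\lambda}$, use the barriers $V_t^+(x-x_0)$. First keep $x_0=0$ and decrease $t$ from $2\lambda^4$ to $(c_3\lambda)^4$. Then move $x_0$ along a segment to any point with $|x_0|=c_2\lambda$.

The gauges satisfy $\mu\approx1$ and $\ell\approx\lambda$, so they are admissible. By (V4), $V_t^+(x-x_0)\ge U(x)-Cc_2\lambda$ on the part of the annulus in $\Gamma$. Thus (7.2) gives the hypotheses of Lemma 4.2. For any fixed small $\delta'>0$ and large $R$,
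$$w_-\prec V^+_{(c_3\lambda)^4}(x-x_0)+\delta'\lambda\qquad\text{in }\overline B_{2A\lambda}.$$

Take $x_0\in\{0\}\times\mathbb R^2$. For $|x|\le c_3\lambda$, the point $x-x_0$ lies outside $\Gamma'$. By (V4), the right side is then at most $-c\lambda<-2D$. Hence $w_-\le\varepsilon R^{-10}$ in $B_{c_3\lambda}$. Letting $R\to\infty$ gives $w_-\equiv0$.

*The upper limit.* Suppose $w_+$ is finite. Evaluating (6.3) at $y=y_j+R$ gives
$$w_+\succ V^-_{R^m}\ \text{ in }\overline B_R,\qquad w_+\succ U+cR^{4\sigma-1}\ \text{ for }R/2\le r\le R.$$
Perform the same two slidings with the lower barriers $Z^-_{t,\alpha}$ and $V_t^-(x-x_0)$. They give
$$w_+\succ V^-_{(c_3\lambda)^4}(x-x_0)-\delta'\lambda\qquad\text{in }\overline B_{2A\lambda}.$$
Now take $x_0\in\mathbb R^5\times\{0\}$. Then $U(-x_0)=8c_*c_2\lambda$, so $w_+(0)\gtrsim\lambda\to\infty$. This is a contradiction.

In both cases the convergence is locally uniform, by Dini's theorem. ∎

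## 8. Proofs of the theorems

**Proof of Theorem B.** Take $u$ from Proposition 6.3 with $\varepsilon=1$. Proposition 7.1 gives the two limits. The strong maximum principle gives $u>0$ and $\partial_yu>0$. By (6.4), $u$ is not one-dimensional. ∎

**Proof of Theorem A.** Fix any $f$ as in Theorem B with $2\int f=1$, and let $u_\varepsilon$ be given by Proposition 6.3.

Each $u_\varepsilon$ minimizes
$$\mathcal E_\varepsilon(v)=\int_B\Big(|\nabla v|^2+2\int_0^{v/\varepsilon}f\Big)$$
in every ball $B$, among nonnegative functions with the same boundary values. This is the classical sliding argument for monotone solutions (compare [AAC]). A minimizer $v$ is a positive solution on $\overline B$. By Proposition 7.1, $u_\varepsilon(x,y-s)<v<u_\varepsilon(x,y+s)$ for large $s$. The strong maximum principle lets us decrease $s$ to $0$. Hence $v=u_\varepsilon$.

By (6.3) and (E2), the $u_\varepsilon$ are locally uniformly bounded and Lipschitz. Along a sequence $\varepsilon\to0$, they converge locally uniformly to a function $u$, and each center $y_j$ converges. The limit is nondecreasing in $y$ and satisfies (6.3) with $\varepsilon=0$. In particular it satisfies (6.4).

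The limit $u$ is a global minimizer. Let $v\ge0$ agree with $u$ outside a compact subset of $B$. Let $\psi\in C_c^\infty(B;[0,1])$ equal $1$ on that subset, and compare $u_\varepsilon$ with $v+(1-\psi)(u_\varepsilon-u)$. Lower semicontinuity and the Lipschitz bound give
$$\int_B\big(|\nabla u|^2+\mathbf 1_{\{u>0\}}\big)\le\liminf\mathcal E_\varepsilon(u_\varepsilon)\le\int_B\big(|\nabla v|^2+\mathbf 1_{\{v>0\}}\big)+C\,|B\cap\{\psi<1\}|.$$
The constant $C$ does not depend on $\psi$, so the last term can be made arbitrarily small.

Proposition 7.1 now applies to $u$. Together with the nondegeneracy in (E1), it shows that for every $\rho$ there is $L$ such that
$$u=0\ \text{ on }B_\rho\times(-\infty,-L],\qquad u>0\ \text{ on }B_\rho\times[L,\infty).$$
By (E3), the free boundary is an analytic graph over $B_\rho$. Since $\rho$ is arbitrary, $\{u>0\}=\{y>g(x)\}$ with $g$ analytic on $\mathbb R^7$, and $u$ is a classical solution. The strong maximum principle gives $\partial_yu>0$ in $\{u>0\}$.

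Finally, by (6.4), the rescaled sets $R^{-1}\{u>0\}$ contain fixed neighborhoods of both $(e_1,0)$ and $(-e_1,0)$ for all large $R$. No half-space has this property. Hence $g$ is not affine. ∎
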